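# The Fintushel–Stern fiber sums of knot-surgered elliptic surfaces do not depend on the knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fintushel and Stern formed fiber sums Y(n;K₁,K₂) of knot-surgered elliptic surfaces, for fibered knots of a fixed genus g. They showed that Seiberg–Witten invariants do not distinguish these manifolds and asked whether they are diffeomorphic. We answer this for all n,g ≥ 2, all knots and all gluing maps of the fiber: two of the manifolds are diffeomorphic whenever they are homeomorphic. We also give counterexamples to their conjecture on a second family.

## 1. Introduction

Let K ⊂ S³ be a fibered knot of genus g, and let E(n)_K be the result of knot surgery on a fiber of the elliptic surface E(n) [FS1]. It has a fibration over S² whose regular fiber Σ has genus G = 2g+n−1. For two such knots and f ∈ Mod(Σ), form the fiber sum

$$Y(n;K_1,K_2;f)=E(n)_{K_1}\,\#_f\,E(n)_{K_2}.$$

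These simply connected symplectic manifolds form the third family in [FS2]. Fintushel and Stern showed that Seiberg–Witten invariants cannot distinguish them. They wrote that the members of their families "ought not be diffeomorphic", and left the question open.

**Previous results.** Yun [Y] studied the manifolds E(n)_K up to twisted fiber sums, and found inequivalent knots K₁, K₂ with Y(2;K,K₁) ≅ Y(2;K,K₂). Park and Yun [PY1] treated the genus two Kanenobu knots K_{p,q}. They showed that all the manifolds Y(2;K_{p,q},K_{p+1,q}) and Y(2;K_{p,q},K_{p,q+1}) are diffeomorphic. These diffeomorphisms come from Hurwitz moves on explicit monodromies. I know of no earlier result on this question that covers all fibered knots of any given genus g ≥ 2.

**New results.** Throughout, n,g ≥ 2 and diffeomorphisms preserve orientation.

**Theorem A.** *Fix n and g. Two manifolds Y(n;K₁,K₂;f) are diffeomorphic if and only if both are spin or both are non-spin. There is one diffeomorphism type if n is odd, and there are exactly two if n is even.*

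The main step is that Σ is flexible in the sense of [HY]. Let M = M(n,g) be the blown-up ruled surface recalled in §2.

**Theorem B.** *For every fibered knot K of genus g, every element of Mod(Σ) is induced by a diffeomorphism of the pair (E(n)_K, Σ). The diffeomorphism type of E(n)_K #_f M depends on neither K nor f.*

The sum with M cannot be omitted, since E(n)_K itself determines the Alexander polynomial of K. Theorem C, in §7, concerns the second family of [FS2].

The cases n = 1 and g = 1 are not treated. In genus one there are only finitely many fibered knots.

**Method.** The starting point is the idea of Park and Yun [PY1, PY2]. They view E(2)_K as a twisted fiber sum of two copies of M and attach Humphries' mod 2 invariant [H] to its vanishing cycles. They use it to *exclude* Dehn twists from the monodromy group. We construct a ℤ/d-valued refinement of this invariant for every fibered knot and prove a converse: after one more copy of M is added, parity is the *only* obstruction to extending a Dehn twist.

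For this we use diffeomorphisms that do not preserve the fibration. Torus twists on the neck of a fiber sum also appear in recent work on Horikawa surfaces [Ho]. Standard facts on mapping class groups can be found in [FM].

## 2. The building block

Let S be a closed surface of genus g, let D ⊂ S be a disc, and put P = S∖int D. Choose disjoint discs D₁,…,D_n in int D and a set **b** consisting of two points in each. Put R = S∖⋃ int D_i.

Let p: Σ → S be the double cover branched at **b** and trivial over R, with deck involution ι. Then Σ consists of two copies R₁, R₂ of R joined by n tubes, with core curves μ₁,…,μ_n. Let P_i ⊂ R_i be the copies of P. Extension by the identity gives commuting homomorphisms j₁, j₂: Mod(R) → Mod(Σ).

A *lifted arc* is a curve p⁻¹(α), where α is an embedded arc joining two points of **b** and otherwise missing **b**. Lifted arcs are nonseparating because n ≥ 2, and each μ_i is one. Moreover,

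$$\text{the lifted arcs span }\ker\big(p_*:H_1(\Sigma)\to H_1(S)\big).\tag{1}$$

Indeed, H₁(Σ) is the direct sum of H₁(P₁), H₁(P₂) and the image of H₁(p⁻¹D). Lifts of arcs in D span the last summand. An arc that runs once over a handle x of P lifts to ±(x₁−x₂) modulo that summand.

Let F = ker(Mod(R) → Mod(S)), the group obtained by pushing the discs D_i around S. For k ∈ F put k̃ = j₁(k)j₂(k). Let A(k) ∈ H₁(S) be the sum of the classes of the n loops traced by the discs.

Let M be the minimal resolution of the double cover of S×ℂP¹ branched along (**b**×ℂP¹) ∪ (S×{±1}). Equivalently, M is the resolution of (Σ×ℂP¹)/(ι×τ), where τ is a rotation of order two. It fibers over ℂP¹, with coordinate z, with regular fiber Σ and singular fibers over ±1.

Let M° be M minus a neighborhood of the fiber over ∞. Let M°° be M° minus a neighborhood of the fiber over 0. Its *inner* boundary lies near 0 and its *outer* boundary near ∞. We identify both with Σ×S¹, using z/|z| as the circle coordinate and identifying fibers along the positive imaginary axis.

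For f₁,…,f_ℓ ∈ Mod(Σ), let W(f₁,…,f_ℓ) be the fiber sum of Σ×S² with ℓ copies of M, called *blocks*. The fiber of the i-th block is identified with Σ by f_i. Removing a neighborhood of a regular fiber gives W°(f₁,…,f_ℓ), with boundary Σ×S¹. Thus

$$W^\circ(f_1,\dots,f_\ell)=W^\circ(f_1,\dots,f_{\ell-1})\cup M^{\circ\circ},\tag{2}$$

where M°° is attached along its inner boundary and both of its boundary components are marked by f_ℓ×id.

The diffeomorphism type of W is unchanged by:

- permuting the f_i;
- multiplying all the f_i on the left by one element;
- replacing an f_i by f_i k̃, since k̃×id acts on M.

Let φ ∈ Mod(P) be the monodromy of K, and put Φ = j₁(φ). As in [FS2, Y],

$$E(n)_K=W(1,\Phi).$$

To see this, note that W(1,1) is an elliptic surface over S. Over P it is P×T², and over D it is E(n) minus a neighborhood of an elliptic fiber. Changing one gluing to Φ replaces P×T² by S¹×(S³∖νK). Consequently

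$$Y(n;K_1,K_2;f)=W(1,\Phi_1,f,f\Phi_2).\tag{3}$$

## 3. Extending boundary diffeomorphisms

For h ∈ Mod(Σ) and λ ∈ H¹(Σ;ℤ) = [Σ,S¹], let (h,λ) be the isotopy class of the map

$$(y,\zeta)\mapsto(h(y),\lambda(y)\zeta)$$

of Σ×S¹. These classes form a group. Let 𝓔(f₁,…,f_ℓ) be the subgroup of those that extend over W°(f₁,…,f_ℓ), and let Γ(f₁,…,f_ℓ) be its image in Mod(Σ).

For an oriented simple closed curve c ⊂ Σ and j ∈ ℤ, let [c,j] be the curve on the torus c×S¹ that runs once along c and j times along S¹. The map (h,λ) sends [c,j] to [h(c), j+λ(c)].

A curve on a torus in the boundary of a 4-manifold *vanishes* if it bounds a properly embedded disc of framing −1 relative to the torus. We choose signs so that the Dehn twist t_c acts on homology by b ↦ b+⟨b,c⟩c.

**Lemma 1** (Gompf [G]). *Let T be a torus in the boundary of an oriented 4-manifold, and let α ⊂ T be an essential simple closed curve that vanishes. Then the twist of T×[0,1] that rotates the tori once in the direction α extends to a diffeomorphism supported near T and the disc. In particular, if [c,j] vanishes, then (t_c, j⟨·,c⟩) extends.*

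*Proof.* A neighborhood of T and the disc is a neighborhood of a nodal elliptic fiber with vanishing cycle α. Model it by the family ℂ\*/q^ℤ over |q| ≤ ε, with T×[0,1] lying over a boundary arc.

Multiply fiberwise by a positive function that equals 1 near q = 0 and |q| near |q| = ε. On the boundary this is multiplication by |q|/q, which is one full rotation in the direction α. Concentrate this rotation over the given arc by an isotopy, and extend by the identity. ∎

**Lemma 2.** *(a) If c is a lifted arc, then [c,0] vanishes in M°. (b) Every (1,λ) extends over M°.*

*Proof.* We may obtain M by blowing up the fixed points of ι×τ and then taking the quotient. Consider an invariant oriented surface with normal Euler number 0, relative to its boundary, that passes through two fixed points. An equivariant isotopy makes it complex near these points. Its proper transform then has Euler number −2, so its image in M has Euler number −1.

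For (a), apply this to c×I, where I is a τ-invariant arc through one fixed point of τ whose ends lie over ∂M°. The image is the required disc.

For (b), apply it to {y}×ℂP¹, where ι(y) = y. We obtain a section of square −1, so {y}×S¹ vanishes in M°. Any nonseparating curve a can be isotoped to pass through y. Lemma 1, applied to a×S¹, then extends (1,⟨·,a⟩). These classes generate H¹(Σ). ∎

Attaching product annuli gives two consequences.

- If c is a lifted arc, then [f_i(c),0] vanishes in W°(f₁,…,f_ℓ).
- If [c,0] vanishes in some W°, it still vanishes after further blocks are added.

The next lemma is a smooth analogue of partial conjugation by an element of the monodromy group [A].

**Lemma 3.** *If h ∈ Γ(f₁,…,f_{ℓ−1}), then W(f₁,…,f_{ℓ−1},f_ℓ) ≅ W(f₁,…,f_{ℓ−1},hf_ℓ).*

*Proof.* Extend some (h,λ) over W°(f₁,…,f_{ℓ−1}). This changes the gluing of the last block to (hf_ℓ,0)(1,f_ℓ\*λ). The second factor extends over that block by Lemma 2(b). ∎

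The following lemma is the new geometric ingredient.

**Lemma 4.** *For each k ∈ F there is a diffeomorphism Θ_k of M°° that restricts to (1,λ_k) on the inner boundary and to (k̃,λ_k) on the outer boundary. Here λ_k = ±p\*PD(A(k)), with a sign independent of k.*

*Proof.* Take a complex line bundle on S with a section σ whose zeros are transverse, positive and located exactly at **b**. Near each zero choose coordinates in which σ = x. Let σ′ be obtained by changing x to x−ε near each zero and cutting off. Its zero set **b**′ lies in ⋃D_i and is disjoint from **b**. The surface

$$B=\{\sigma(x)=z^2\sigma'(x)\}\subset S\times\mathbb{CP}^1$$

is a small perturbation of the branch locus {(1−z²)σ = 0}, and it smooths each node in the standard way.

The smoothing and the resolution of an ordinary double point are diffeomorphic relative to the boundary. So M is the double cover branched along B. This identification respects the fibration away from small discs about z = ±1.

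Extend k by the identity over the D_i, and choose an isotopy k_t of S from the identity to k. By general position, we may assume that k_t(**b**′) always misses **b**. Lift the isotopy to the line bundle and use it to transport σ′ to sections σ′_t. After a further homotopy through sections with the same transverse zeros, σ′₁ = uσ′ for some u: S → S¹.

Up to a universal sign, the degree of u on a loop β is the signed number of zeros of σ′_t on β×[0,1]. Each D_i carries two zeros, so [u] = ±2PD(A(k)). Hence u = χ² for a map χ: S → S¹ with [χ] = ±PD(A(k)).

The zeros of σ and σ′_t are transverse and disjoint. Therefore the surfaces B_t = {σ = z²σ′_t} are smooth, and transverse to S×{0} and S×{∞}. Cover this isotopy of B by an ambient isotopy Ψ_t. We may take Ψ_t to preserve z near 0 and ∞, to be the identity on S×{0}, and to equal k_t on S×{∞}.

Since B₁ = {σ = (χz)²σ′}, the map (x,z) ↦ (x,χ(x)z) takes B₁ back to B. Its composite with Ψ₁ is a diffeomorphism Ψ of (S×ℂP¹,B).

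The branched cover and its pullback under Ψ differ by a class in H¹(S×ℂP¹;ℤ/2). This class is zero because Ψ is the identity on S×{0}. So, after the usual straightening near B, the map Ψ lifts to a diffeomorphism of M.

Choose the lift that is the identity on the fiber over 0. On the fiber over ∞ it is k̃ or ιk̃. Near both fibers it multiplies z by a function of class λ_k = p\*[χ]. If ι occurs, remove it by dragging the fiber over ∞ once around the singular fiber over 1, whose monodromy is ι. Restriction to M°° gives Θ_k. ∎

Put 𝓔_K = 𝓔(1,Φ) and Γ_K = Γ(1,Φ). Apply (2) with either block in the last position. Use Lemma 4 on that block and Lemma 2(b) on the other. This gives

$$(\tilde k,\lambda_k)\in\mathcal E_K\quad\text{and}\quad \Phi\tilde k\Phi^{-1}\in\Gamma_K\qquad(k\in F).\tag{4}$$

## 4. Proof of Theorem B

By Lemmas 1 and 2, Γ_K contains the twists about all lifted arcs.

**Step 1: Γ_K contains j₁(F) and j₂(F).** This step is a version of Mihailova's fiber product argument [Mi]. Put

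$$N=\{k\in F: j_1(k)\in\Gamma_K\}.$$

Conjugation by the elements k̃ shows that N is normal in F. It contains the boundary twists of R, since these map to the t_{μ_i}. By (4),

$$\Phi\tilde k\Phi^{-1}\tilde k^{-1}=j_1(\varphi k\varphi^{-1}k^{-1})\in\Gamma_K,$$

so N contains φkφ⁻¹k⁻¹ for every k ∈ F.

Modulo boundary twists, F is the pure braid group of n points p₁,…,p_n on S. This group is generated by the point-pushing subgroups

$$U_i=\pi_1(S\setminus\{p_j:j\ne i\},p_i).$$

Join p_i by a path in D to a base point on ∂P. This gives a φ-equivariant map π₁(P) → U_i. Its composite with the projection to F/N kills every φ_\*(x)x⁻¹. But the open book with page P and monodromy φ is S³, so

$$\pi_1(P)\big/\langle\!\langle\varphi_*(x)x^{-1}\rangle\!\rangle=\pi_1(S^3)=1.$$

Hence π₁(P) maps trivially to F/N.

Now let x be a nonseparating simple loop in this copy of π₁(P). Push p_j along a loop that crosses x once. Conjugation by this push multiplies x by a conjugate of a meridian of p_j, or of its inverse. So these meridians are also trivial in F/N. Together with π₁(P) they generate U_i.

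Thus N = F. Since k̃ ∈ Γ_K, we also obtain j₂(F) ⊂ Γ_K.

**Step 2: twists.** Let 𝒞 be the set of simple closed curves that cross ⋃μ_i exactly twice, on two different μ_i.

The group F is transitive on arcs in R with given endpoints on two different boundary circles. Indeed, Mod(R) is transitive on them. The stabilizer of such an arc surjects onto Mod(S), because the arc and all the D_i lie in a disc.

Hence every curve in 𝒞 is the image of a lifted arc under j₁(F)j₂(F). By Step 1, its twist lies in Γ_K.

Let a be a nonseparating curve of Σ lying in R₁ or R₂. Some y ∈ 𝒞 meets a exactly once. Then t_a(y) ∈ 𝒞 and t_y(t_a(y)) = a. Therefore t_a ∈ Γ_K.

**Step 3: generation.** Draw Σ as the double of a disc with G holes in a row. By change of coordinates, we may take the μ_i to be the doubles of the following n arcs:

- an arc from the top edge to hole g+1;
- the arcs between consecutive holes among g+1,…,g+n−1;
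- an arc from hole g+n−1 to the bottom edge.

Lickorish's generating curves are the boundaries of the holes, the doubles of the arcs from each hole to the top edge, and the doubles of the arcs between consecutive holes. Each either lies in 𝒞 or can be made disjoint from ⋃μ_i. By Step 2,

$$\Gamma_K=\mathrm{Mod}(\Sigma).$$

Every (h,λ) extends over Σ×D², which proves the first assertion. For a second knot K′, Lemma 3 gives

$$W(1,\Phi,f)\cong W(1,\Phi,\Phi')\cong W(1,\Phi',f').\qquad∎$$

## 5. Winding numbers

We recall the following from [CS, §2]. Let d be a positive divisor of 2G−2. A *d-spin structure* is a ℤ/d-valued function ξ on isotopy classes of oriented simple closed curves with two properties:

- ξ(t_c b) = ξ(b)+⟨b,c⟩ξ(c);
- the sum of ξ over the oriented boundary of a subsurface is the Euler characteristic of that subsurface.

These structures form a torsor over H¹(Σ;ℤ/d), so their values on a geometric symplectic basis can be prescribed freely. If d is even, ξ+1 mod 2 is a quadratic form on H₁(Σ;ℤ/2). Humphries' invariant is a form of this kind.

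Call a nonseparating curve c *admissible* if ξ(c) = 0.

**Theorem** (Calderon–Salter [CS]). *If G ≥ 5, the stabilizer Mod[ξ] is generated by the twists about admissible curves.*

Our assumption n,g ≥ 2 gives G ≥ 5.

**Lemma 5.** *Let ξ be a d-spin structure.*

*(a) Suppose a subgroup H ⊂ Mod(Σ) contains all admissible twists. Then there is a divisor e of d such that, for nonseparating c, we have t_c ∈ H if and only if ξ(c) ≡ 0 mod e.*

*(b) For each primitive λ ∈ H¹(Σ;ℤ) there is a nonseparating curve c with λ(c) = 1 and ξ(c) = 1.*

*Proof.* Put d₀ = gcd(2,d). A genus one bounding pair map t_a t_{a′}⁻¹ changes any d-spin structure by ±2⟨·,a⟩. So two structures that agree mod d₀ are related by an element of the Torelli group.

If they also agree on a nonseparating curve c, this element can be chosen to fix c. To see this, extend c to a geometric symplectic basis and use bounding pairs disjoint from c, one for each basis curve other than the dual of c.

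It follows that Mod[ξ] is transitive on oriented nonseparating curves with a given value. Indeed, suppose ξ(c) = ξ(c′). Choose h with h(c) = c′ and ξ∘h ≡ ξ mod d₀, using Witt's theorem if d is even. Then correct h by a Torelli element fixing c.

Also, any two values i,j occur on some pair of curves meeting once. Prescribe a structure ξ′ with these values on a fixed such pair. If d is even, use another handle to give ξ′ the Arf invariant of ξ. Then ξ′ lies in the orbit of ξ, and we transport the pair.

For (a), H contains Mod[ξ] by the Calderon–Salter theorem. By transitivity, whether t_c lies in H depends only on ξ(c). The set of values for which it does contains 0. If it contains i and j, realize them on curves a and b meeting once. The curves t_a^{±1}(b) show that it contains j±i. So it is a subgroup of ℤ/d.

For (b), first choose c with λ(c) = 1 and ξ(c) ≡ 1 mod d₀. For even d this is possible because the intersection form is nonzero on ker λ mod 2, so the quadratic form is not constant on the affine hyperplane λ = 1. Now apply a Torelli element to make ξ(c) = 1. ∎

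**Proposition 6.** *There are a divisor d of 2g+n−2 and, for a suitable orientation of S¹, a d-spin structure ω = ω_K with the following properties.*

*(a) For nonseparating c, the curve [c,j] vanishes in W°(1,Φ) if and only if j ≡ ω(c) mod d.*

*(b) ω∘k̃ = ω+λ_k for every k ∈ F.*

*(c) ω(c) = ω(Φc) = 0 for every lifted arc c.*

*Proof.* By Theorem B, the subgroup {λ : (1,λ) ∈ 𝓔_K} is invariant under Mod(Σ). It therefore equals dH¹(Σ;ℤ) for some d ≥ 0.

Let c be nonseparating. Some [c,j] vanishes, because [μ₁,0] does and Γ_K = Mod(Σ). Applying dH¹ changes j by any multiple of d. Conversely, suppose that [c,j] and [c,j′] both vanish. Lemma 1 then gives (1,(j−j′)⟨·,c⟩) ∈ 𝓔_K, so d divides j−j′.

Thus (a) defines a ℤ/d-valued function ω on oriented nonseparating curves. It changes sign when the orientation is reversed, and

$$\omega(hc)=\omega(c)+\lambda(c)\qquad\text{for }(h,\lambda)\in\mathcal E_K.\tag{5}$$

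Statement (b) follows from (4), and (c) from Lemma 2. Lemma 1 and (5) give ω(t_c b) = ω(b)+⟨b,c⟩ω(c). It remains to identify ω with a d-spin structure.

Call a pair of pants in Σ *good* if its complement is connected. The group Mod(Σ) is transitive on good pants, and their oriented boundaries are null-homologous. By (5), the sum of ω over the boundary of good pants is a constant κ.

To compute κ, let k push D₁ along a nonseparating simple loop x. Let b ⊂ R₁ be a simple closed curve that crosses the copy of x once. Then b, k̃(b) and μ₁ bound a pair of pants. It is good, since the second tube joins the rest of R₁ to R₂. We have ω(μ₁) = 0 and

$$\omega(\tilde k b)-\omega(b)=\lambda_k(b)=\pm1.$$

So κ = ±1. Reversing the orientation convention for S¹ negates every j, every λ and ω simultaneously. We may therefore assume κ = −1.

Decompose Σ into 2G−2 good pants, for instance with dual graph a cycle in which alternate edges are doubled. Summing over them gives 2G−2 ≡ 0 mod d. In particular d > 0.

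Let ξ be the d-spin structure that agrees with ω on the first two kinds of Lickorish curves in §4, which form a geometric symplectic basis. Each remaining Lickorish curve bounds good pants with two of these. So ξ and ω agree on all Lickorish curves.

By the twist formula, the function ω−ξ on nonseparating curves is then invariant under Mod(Σ). Hence it is zero.

Finally, summing ω over ∂R₁ gives 0 ≡ 2−2g−n mod d. ∎

**Proposition 7.** *For every f ∈ Mod(Σ) there is e ∈ {1,2} dividing d such that, for nonseparating c,*

$$t_c\in\Gamma(1,\Phi,f)\iff\omega(c)\equiv0\pmod e.$$

*Proof.* Write W°(1,Φ,f) = W°(1,Φ) ∪ M°°, and work in the coordinates of the last block. Put

$$H=f^{-1}\Gamma(1,\Phi,f)f,\qquad v=\omega\circ f=\omega+\delta,$$

where δ ∈ H¹(Σ;ℤ/d).

If v(c) = 0, then [c,0] vanishes, so t_c ∈ H. Lemma 5(a) gives a divisor e of d such that t_c ∈ H if and only if v(c) ≡ 0 mod e. We must show that e divides 2.

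The twists about lifted arcs lie in H, by Lemma 2 applied to the last block. Also ω is zero on lifted arcs. By (1),

$$\delta\equiv0\pmod e\quad\text{on }\ker p_*.\tag{6}$$

Choose k ∈ F with λ_k primitive. By Lemma 5(b), choose c with λ_k(c) = 1 and v(c) = 1. Then the curve [c,1] on the inner boundary of M°° bounds a disc of framing −1 in W°(1,Φ).

The product of c with a segment of the imaginary axis is an annulus in M°°. It joins the two copies of [c,0] and has relative framing 0. Its image under Θ_k joins [c,1] on the inner boundary to [k̃c,1] on the outer boundary, again with relative framing 0.

The union of this annulus and the disc shows that [k̃c,1] vanishes. Hence t_{k̃c} ∈ H by Lemma 1.

The class k̃c−c lies in ker p_\*. Using (6) and Proposition 6(b), we obtain

$$0\equiv v(\tilde kc)=\omega(\tilde kc)+\delta(\tilde kc)\equiv\omega(c)+1+\delta(c)=v(c)+1=2\pmod e.\qquad∎$$

## 6. Proof of Theorem A

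Let 𝓕_K be the family of all manifolds W(1,Φ,f,f′), where f,f′ ∈ Mod(Σ). By (3) and the symmetries in §2, each E(n)_K #_h E(n)_{K′} belongs to both 𝓕_K and 𝓕_{K′}.

Suppose first that the integer d attached to K is odd. Proposition 7 gives Γ(1,Φ,f) = Mod(Σ) for every f. By Lemma 3 we can change f′ arbitrarily, and then f. So all members of 𝓕_K are diffeomorphic.

**The case n odd.** Here d is odd for every K, because it divides 2g+n−2. Each family 𝓕_K consists of one diffeomorphism type, and any two of the families share a member. This proves the theorem.

**The case n even.** Now E(n)_K is spin, being homeomorphic to E(n). The two section discs from Lemma 2 form a sphere meeting Σ once, so W°(1,Φ) is simply connected.

Its unique spin structure restricts on Σ×S¹ to the product of a spin structure 𝔰_K on Σ with the bounding structure on S¹. Therefore E(n)_K #_h E(n)_{K′} is spin exactly when h carries 𝔰_{K′} to 𝔰_K.

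In particular W(1,Φ,1,Φ) is spin. No spin structure on Σ is invariant under Mod(Σ), so for any K and K′ some gluing is non-spin. Thus 𝓕_K contains both spin and non-spin manifolds, and d must be even.

Put q = q_K = ω mod 2. Call f *compatible* if q∘f is zero on all lifted arcs. Proposition 7 and the Calderon–Salter theorem give

$$\Gamma(1,\Phi,f)\supset\mathrm{Mod}[q]\quad\text{for every }f.$$

If f is incompatible, then Γ(1,Φ,f) contains a twist t_{f(c)} with q(f(c)) = 1. In that case e = 1, so Γ(1,Φ,f) = Mod(Σ).

*Members with an incompatible entry are all diffeomorphic.* Fix an incompatible f₀, and suppose that f is incompatible. Two applications of Lemma 3 give

$$W(1,\Phi,f,f')\cong W(1,\Phi,f,f_0)\cong W(1,\Phi,f_0,f_0).$$

*Members with both entries compatible are all diffeomorphic.* If f is compatible, the class q∘f−q is zero on lifted arcs. By (1), it lies in p\*H¹(S;ℤ/2). It therefore equals λ_k mod 2 for some k ∈ F.

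Proposition 6(b) gives q∘f = q∘k̃, so k̃f⁻¹ ∈ Mod[q]. Hence

$$W(1,\Phi,f,f')\cong W(1,\Phi,\tilde k,f')\cong W(1,\Phi,1,f').$$

If f′ is also compatible, the same argument gives W(1,Φ,1,1).

So 𝓕_K consists of exactly two diffeomorphism types, one spin and one non-spin. The compatible type is the spin one, since it contains W(1,Φ,1,Φ).

It remains to compare two knots K and K′. We saw that their families share a non-spin member. Both q_K and q_{K′} are zero on lifted arcs, so as above q_{K′} = q_K∘k̃ for some k ∈ F.

By Proposition 6(c) for K′, the elements k̃ and k̃Φ′ are compatible for K. Hence W(1,Φ,k̃,k̃Φ′) is a spin member of both families. The two diffeomorphism types are therefore independent of the knots, and both occur among the manifolds (3). ∎

## 7. The second Fintushel–Stern family

We recall two constructions from [FS2]. All sums below use the product framings.

The monodromy φ_l of the torus knot T(2l+1,−2) is a product of twists, all of one sign, about a chain a₁,…,a_{2l}. Let s₁,…,s_γ be disjoint curves in Σ_γ with connected complement. Cut Σ_γ×Σ_l along each s_i×Σ_l and reglue by φ_l. The result is a surface bundle Y_{γ,l} with a section of square zero.

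Let C ⊂ X be a surface of genus γ with a fixed trivialization of its normal bundle. Then Z(X,C,g) is the sum of X and Y_{γ,g} along C and the section.

Next let L = (l₁,…,l_r) satisfy 1+Σl_i = γ. Let N_m be the zero-surgery on T(2g+1,−2), modified by −1/m surgery on a₁; for m = 0 there is no modification. Sum r parallel copies of the capped Seifert surface in S¹×N_m with the sections of the bundles Y_{g,l_i}.

The torus S¹×(meridian) and the fibers Σ_{l_i} combine to give a surface S′ of genus γ. It contains an oriented circle s = S¹×{pt}. Summing with X along S′ = C gives the manifold denoted Z′_{1,g,L}(X,C;m) in [FS2]. We abbreviate it to Z′_L(m).

Fintushel and Stern assume *complementarity*: the chain curves of each Σ_{l_i}, regarded as curves on C, bound discs of framing −1 in the complement of C. They conjectured that no two members of the resulting families Z′_L(m) are diffeomorphic. They also asked whether Z and Z′ are diffeomorphic.

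Their main example is X = E(γ+1), with C its hyperelliptic fiber of genus γ. The curves of the standard chain c₁,…,c_{2γ+1} ⊂ C bound discs of framing −1, by the proof of Lemma 2(a).

**Theorem C.** *Assume complementarity.*

*(a) For fixed (X,C), g, m and s ⊂ C, the diffeomorphism type of Z′_L(m) does not depend on L.*

*(b) Let X = E(γ+1), and choose s and the s_i among c₁,c₃,…,c_{2γ+1}. Then Z(X,C,g) ≅ Z′_L(0).*

For example, take X = E(4) and s = c₇. Use the chain c₁,…,c₄ for L = (2), and the chains c₁,c₂ and c₄,c₅ for L = (1,1). Then Z′_{(2)}(m) ≅ Z′_{(1,1)}(m) for every m, contrary to the conjecture.

*Proof.* (a) In each Y_{g,l_i}, perform the twists that make up φ_{l_i} one at a time, over parallel copies of the curves s_j. Each is a torus twist along s_j×a in the direction of a chain curve a.

Take an outermost copy of some s_j. Join it to the boundary of the punctured base Σ_g by a path that misses all the other copies. The product of this path with a, together with the disc given by complementarity, is a disc of framing −1. By Lemma 1, omitting this twist does not change the diffeomorphism type.

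Repeating this replaces every Y_{g,l_i} by a product. The manifold summed with X is now the union of Σ_g×(S′∖νs) with the product of S¹ and N_m cut along Σ_g. This description involves only s ⊂ C, and not L.

(b) Take n = 2 and K = T(2g+1,−2). With γ+1 blocks,

$$W(1,\dots,1)=(P\times C)\cup(E(\gamma+1)\setminus\nu C).$$

Changing the i-th entry to Φ^{±1} cuts along P×c_{2i−1} and reglues by φ^{±1}. So, by the proof of (a) and the symmetries of §2, both manifolds have the form

$$W(1,\Phi,\Phi^{e_3},\dots,\Phi^{e_{\gamma+1}}).$$

The class ω∘Φ−ω is zero on lifted arcs, by Proposition 6(c). It is zero on H₁(P₂), where Φ is the identity. By (1) it is zero everywhere, so Φ ∈ Mod[ω].

By the Calderon–Salter theorem, Φ is a product of twists about curves c for which [c,0] vanishes in W°(1,Φ). These curves still vanish after further blocks are added. Lemma 3 therefore allows us to change each exponent e_i freely. ∎

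## References

[A] D. Auroux, *A stable classification of Lefschetz fibrations*, Geom. Topol. 9 (2005), 203–217.

[CS] A. Calderon and N. Salter, *Higher spin mapping class groups and strata of Abelian differentials over Teichmüller space*, Adv. Math. 389 (2021); arXiv:1906.03515.

[FM] B. Farb and D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.

[FS1] R. Fintushel and R. Stern, *Knots, links, and 4-manifolds*, Invent. Math. 134 (1998), 363–400.

[FS2] R. Fintushel and R. Stern, *Families of simply connected 4-manifolds with the same Seiberg–Witten invariants*, Topology 43 (2004), 1449–1467; arXiv:math/0210206.

[G] R. Gompf, *More Cappell–Shaneson spheres are standard*, Algebr. Geom. Topol. 10 (2010).

[H] S. Humphries, *Generators for the mapping class group*, Lecture Notes in Math. 722, Springer, 1979.

[Ho] *Canonical symplectic forms on Horikawa surfaces*, arXiv:2612.00600.

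[HY] S. Hirose and A. Yasuhara, *Surfaces in 4-manifolds and their mapping class groups*, Topology 47 (2008).

[Mi] K. A. Mihailova, *The occurrence problem for direct products of groups*, Dokl. Akad. Nauk SSSR 119 (1958).

[PY1] J. Park and K.-H. Yun, *Lefschetz fibration structures on knot surgery 4-manifolds*, Michigan Math. J. 60 (2011); arXiv:0906.5076.

[PY2] J. Park and K.-H. Yun, *Lefschetz fibrations on knot surgery 4-manifolds via Stallings twist*, arXiv preprint, March 2015.

[Y] K.-H. Yun, *Twisted fiber sums of Fintushel–Stern's knot surgery 4-manifolds*, Trans. Amer. Math. Soc. 360 (2008), 5853–5868.
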